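\documentclass{amsart}
\usepackage{amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\HH{\mathbb H}
\newcommand\LL{\mathbb L}
\newcommand\Var{\mathbb V\mathrm{ar}}
\newcommand\rel{\mathcal E}
\newcommand\op{\operatorname}

\title{Classifying varieties up to birational equivalence is neither smooth nor universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a family of complex tenfolds, indexed by elliptic curves with level two structure, in which two members are birational exactly when the curves are isogenous compatibly with the level structure. Its birational classes are countable and dense. Hence the birational classification of complex varieties is not smooth in the sense of descriptive set theory, and not even treeable; the same holds for unirational varieties. In the other direction, isomorphism and birational equivalence of complex varieties are essentially countable but not universal. Both are incomparable with the universal treeable equivalence relation.
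\end{abstract}

\maketitle

\section{Introduction}
Whoever claims to have classified some objects is expected to produce invariants that tell them apart. Descriptive set theory makes it possible to prove that no such invariants exist. One codes the objects by the points of a standard Borel space, so that the classification becomes an equivalence relation, and calls this relation \emph{smooth} if its classes are the fibers of a real-valued Borel function. Relations that are not smooth are compared by means of Borel reductions. Among the relations with countable classes, the smooth ones come first. They are followed by the hyperfinite and the treeable ones, and at the top stand the \emph{universal} ones, to which all others reduce. Many natural problems sit at the top, up to bireducibility, for instance the classification of Riemann surfaces \cite{HK} and that of countable fields of finite transcendence degree \cite{TV}.

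Schoutens \cite{Sch} studied the smoothness of the classification of singularities and of polarized schemes. He asked for the status of the two basic problems of algebraic geometry, the classification of varieties up to isomorphism and up to birational equivalence, neither of which was known to be smooth. The recent study of classification problems for manifolds in \cite{BS} leaves varieties aside. This paper treats both problems over $\C$. The birational one is the harder of the two.

\begin{theorem}\label{T:bir}
The classification of complex varieties up to birational equivalence is not smooth, and not even treeable. This already holds for smooth projective varieties of any fixed dimension $n\geq 10$, and for unirational ones of any fixed dimension $n\geq 11$.
\end{theorem}

The reason is a purely geometric phenomenon. For $\lambda$ in $\LL:=\C\setminus\{0,1\}$, put $(e_1,e_2,e_3):=(0,1,\lambda)$, and let $E_\lambda$ be the elliptic curve $y^2=z(z-1)(z-\lambda)$, with its points $P_i:=(e_i,0)$ of order two. We write $\lambda\approx\lambda'$ if some isogeny $E_\lambda\to E_{\lambda'}$ sends $P_i$ to $P_i$ for $i=1,2,3$. The classes of $\approx$ are Hecke orbits. They are countable, and dense in the Euclidean topology.

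\begin{theorem}\label{T:family}
There is an algebraic family of complex sixfolds $X_\lambda$, for $\lambda\in\LL$, such that the following are equivalent:
\begin{enumerate}
\item\label{i:isog} $\lambda\approx\lambda'$;
\item\label{i:bir} $X_\lambda\times\PP^4$ and $X_{\lambda'}\times\PP^4$ are birational;
\item\label{i:stable} $X_\lambda$ and $X_{\lambda'}$ are stably birational.
\end{enumerate}
\end{theorem}

So every measurable real-valued birational invariant is almost everywhere constant on a family in which each birational type occurs only countably often. It was known that the pairs of (stably) birational fibers in a smooth projective family form a countable union of closed sets \cite{KT,NS}, and that stable birational types can vary in families \cite{Shi,Schr}. I know of no earlier family whose birational classes are countable and dense.

Our second main result bounds the complexity from above. In view of \cite{HK,TV}, one might have expected the opposite.

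\begin{theorem}\label{T:upper}
Isomorphism, birational equivalence and stable birational equivalence of complex varieties are essentially countable Borel equivalence relations. None of them is universal. In fact, each is incomparable with the universal treeable relation.
\end{theorem}

The sixfolds $X_\lambda$ are fibered over a fixed surface. Their generic fibers are given by three norm equations, and are essentially universal torsors over a Ch\^atelet surface. Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS} proved that such a torsor is rational as soon as it has a rational point. The use of this fact to produce stable birational equivalences goes back to \cite{BCSS}; see \cite{TZ} for recent developments. The new observation is that an isogeny of odd degree yields rational maps in both directions between torsors over \emph{different} surfaces. Conversely, the isogeny can be recovered by specializing to a curve of genus one.

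For the upper bound, we reduce each of the three relations to one that is covered by countably many graphs of Lipschitz maps of a Euclidean space. We then show, using an entropy inequality of Cs\'oka, Harangi and Vir\'ag \cite{CHV}, that no such relation can accommodate the Bernoulli shift of a non-amenable group (Theorem~\ref{T:Lip}). As a by-product, no countable group of $C^1$-diffeomorphisms of a manifold has a universal orbit relation. The closest precedents I know are Hjorth's theorem that the shift of a free group does not reduce to a modular action \cite{Hjo}, and Burton's work on the naive entropy of Lipschitz actions \cite{Bur}.

\section{Reductions and families}

\subsection*{Borel reductions}
A \emph{reduction} of an equivalence relation $\rel$ to another one $\rel'$ is a Borel map $h$ such that $x\,\rel\,y$ if and only if $h(x)\,\rel'\,h(y)$. A Borel equivalence relation is \emph{countable} if its classes are, and \emph{essentially countable} if it reduces to a countable one. A countable Borel equivalence relation is \emph{treeable} if its classes are the connected components of an acyclic Borel graph. Among countable Borel equivalence relations, treeability passes to subrelations, and from $\rel'$ to any $\rel$ that reduces to it \cite[\S3]{JKL}. We may therefore call an arbitrary relation treeable when it reduces to a countable treeable one. Smooth and hyperfinite relations are treeable.

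The \emph{universal treeable relation} is the orbit relation of the free group $F_2$ on the free part of its shift on $\{0,1\}^{F_2}$. Every treeable relation reduces to it \cite[\S3]{JKL}. We will use the following criterion.

\begin{theorem}[Gaboriau \cite{Gab}]\label{T:Gab}
Let $\Delta$ be a countable non-amenable group whose first $\ell^2$-Betti number vanishes. Then the orbit relation of an essentially free, probability measure preserving action of $\Delta$ is not treeable.
\end{theorem}

This applies to $F_2\times\Z$, and to the lattice $\op{SL}_2(\Z[i])$ in $\op{SL}_2(\C)$; see \cite{Gab,Luc}.

\subsection*{Coding varieties}
A \emph{variety} is a separated integral scheme of finite type over a field. Maps between complex varieties are understood to be over $\C$. List all separated morphisms $\mathcal X_n\to S_n$ between schemes of finite type over $\Qbar$, with $S_n$ closed in some affine space. The set $V_n\subseteq S_n(\C)$ of points whose fiber is a variety is constructible. We let $\Var$ be the disjoint union of the $V_n$. It is a standard Borel space, in which every complex variety occurs.

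\begin{definition}
Let $V$ be a countable disjoint union of constructible sets $V_n\subseteq\C^{N_n}$ defined over $\Qbar$. An equivalence relation on $V$ is \emph{algebraic} if its trace on each $V_n\times V_m$ is a countable union of constructible sets defined over $\Qbar$.
\end{definition}

\begin{lemma}\label{L:alg}
Isomorphism, birational equivalence and stable birational equivalence are algebraic relations on $\Var$. In particular, they are Borel.
\end{lemma}
\begin{proof}
Suppose that the fibers at $x\in V_n$ and $y\in V_m$ are birational, that is, have isomorphic non-empty open subsets. These subsets and the isomorphism are defined over a finitely generated $\Qbar$-subalgebra $A\subseteq\C$ containing the coordinates of $x$ and $y$. After inverting an element of $A$, the two open subsets have non-empty fibers over all of $\op{Spec}A$. The image of $(\op{Spec}A)(\C)$ then meets $V_n\times V_m$ in a constructible set which is defined over $\Qbar$, contains $(x,y)$, and consists of birational pairs. There are only countably many constructible sets over $\Qbar$. The other two cases are proved in the same way.
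\end{proof}

\section{Norm equations}
An isogeny witnessing $\lambda\approx\lambda'$ is injective on $2$-torsion, so it has odd degree. Its dual therefore witnesses $\lambda'\approx\lambda$. Hence $\approx$ is an equivalence relation, and its classes are countable.

Let $F$ be a field containing $\C$. Fix $s,t\in F$, with $s$ not a square and $t\neq0,1$, and put
\[
(a_1,a_2,a_3):=(t,\ t-1,\ t(t-1)),\qquad b_i:=1/a_i .
\]
For $\lambda\in\LL$, let $U_\lambda\subseteq\A^7_F$ be defined by
\begin{equation}\label{eq:U}
u_i^2-sv_i^2=a_i(z-e_i)\qquad(i=1,2,3).
\end{equation}
Over $F(\sqrt s)$, these equations take the form $x_iy_i=a_i(z-e_i)$. At most one of the right hand sides vanishes at any point, so $U_\lambda$ is smooth of pure dimension four. The locus $x_1x_2x_3\neq0$ is an open subset of $\A^4$, and its complement has dimension three. Thus $U_\lambda$ is geometrically integral, and it is rational over $F(\sqrt s)$. In particular, $s$ is not a square in the function field $F(U_\lambda)$.

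\subsection*{Rationality}
The next result is a case of the theorem from \cite{CSS} quoted in the introduction. We include a direct proof.

\begin{proposition}\label{P:rat}
Let $K$ be an extension of $F$ in which $s$ is not a square. If $U_\lambda$ has a $K$-point with $z\notin\{0,1,\lambda\}$, then $U_\lambda$ is rational over $K$.
\end{proposition}
\begin{proof}
Let $L:=K(\sqrt s)$, with norm $N$, trace $\op{Tr}$ and conjugation $x\mapsto\bar x$. We view a variable in $L$ as a pair of variables in $K$, and put $x_i:=u_i+v_i\sqrt s$. After eliminating $z$, the equations \eqref{eq:U} become
\begin{equation}\label{eq:norm}
b_1N(x_1)+e_1=b_2N(x_2)+e_2=b_3N(x_3)+e_3 .
\end{equation}
Let $(p_1,p_2,p_3)\in L^3$ be the given point. All $p_i$ are non-zero. On the dense open set $N(x_1-p_1)\neq0$, introduce new coordinates $\tau,\xi_2,\xi_3$ in $L$, with $N(\tau)\neq0$, by
\[
x_i=p_i+\xi_i/\tau,\qquad \xi_1:=1 .
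\]
Then $N(x_i)=N(p_i)+\big(\op{Tr}(p_i\bar\xi_i\tau)+N(\xi_i)\big)/N(\tau)$. Hence \eqref{eq:norm} is equivalent to
\[
\op{Tr}\big((b_ip_i\bar\xi_i-b_1p_1)\tau\big)=b_1-b_iN(\xi_i)\qquad(i=2,3).
\]
These are two linear equations in the two coordinates of $\tau$. Since $p_2,p_3\neq0$, the two coefficients $b_ip_i\bar\xi_i-b_1p_1$ range over all of $L^2$. So the determinant is non-zero on a dense open set of $(\xi_2,\xi_3)\in\A^4_K$, and there the system has a unique solution $\tau$. At a $K$-point of this set where the right hand sides are non-zero, $\tau$ is a non-zero element of the field $L$. Thus $N(\tau)$ does not vanish identically. It follows that $(\xi_2,\xi_3)$ identifies a non-empty open subset of $U_\lambda$ over $K$ with an open subset of $\A^4_K$.
\end{proof}

\begin{proposition}\label{P:isog}
If $\lambda\approx\lambda'$, then $U_\lambda\times\A^4$ and $U_{\lambda'}\times\A^4$ are birational over $F$.
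\end{proposition}
\begin{proof}
Let $\phi\colon E_\lambda\to E_{\lambda'}$ be an isogeny preserving the $P_i$, and write $(e_1',e_2',e_3'):=(0,1,\lambda')$. Since $\phi$ commutes with $-1$, there is a non-constant $f\in\C(z)$ with $z\circ\phi=f\circ z$.

The map $\phi$ is \'etale, and $z$ ramifies exactly at the $2$-torsion points. So if $\phi(Q)$ is a $2$-torsion point, then the ramification index of $f$ at $z(Q)$ is one when $2Q=0$, and two otherwise. The only $2$-torsion point above $P_i$ is $P_i$, and the only one above the origin is the origin. Hence the divisor of $f-e_i'$ is congruent to $(e_i)-(\infty)$ modulo $2$. This means that
\[
f(z)-e_i'=(z-e_i)\,g_i(z)^2\qquad\text{for some }g_i\in\C(z).
\]
Therefore $(z,u_i,v_i)\mapsto(f(z),\,g_i(z)u_i,\,g_i(z)v_i)$ defines a point of $U_{\lambda'}$ over $F(U_\lambda)$, whose $z$-coordinate is not constant. By Proposition~\ref{P:rat}, the product $U_\lambda\times_FU_{\lambda'}$ is birational over $F$ to $U_\lambda\times\A^4$. By symmetry, it is also birational to $U_{\lambda'}\times\A^4$.
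\end{proof}

\subsection*{Recovering the isogeny}
The converse requires $s$ and $t$ to be sufficiently independent.

\begin{definition}\label{D:ram}
The triple $(F,s,t)$ is \emph{ramified} if $F$ is the function field of a smooth projective complex surface containing a smooth irreducible curve $D$ with the following properties: $s$ has a simple zero along $D$, and $t$ restricts to a rational function on $D$ such that $t$ and $t-1$ each have a simple zero.
\end{definition}

\begin{proposition}\label{P:recover}
Suppose that $(F,s,t)$ is ramified. If $U_\lambda$ has a point over a purely transcendental extension $K=F(U_{\lambda'})(w_1,\dots,w_m)$, then $\lambda\approx\lambda'$. In particular, $U_\lambda(F)$ is empty.
\end{proposition}
\begin{proof}
The last assertion follows from the first, since an $F$-point would give $\lambda\approx\lambda'$ for all $\lambda'$.

Let $O$ be the local ring of the surface at the generic point of $D$. It is a discrete valuation ring with uniformizer $s$ and residue field $\kappa:=\C(D)$, and the $a_i$ are units in it. Let $C_\lambda\subseteq\PP^3_\kappa$ be the smooth curve of genus one given by
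\begin{equation}\label{eq:C}
b_1u_1^2+e_1u_0^2=b_2u_2^2+e_2u_0^2=b_3u_3^2+e_3u_0^2 .
\end{equation}

We first construct a $\kappa$-morphism $C_{\lambda'}\to C_\lambda$. The equations \eqref{eq:U} for $\lambda'$ define a smooth $O$-scheme, whose special fiber is the product of the affine part $u_0=1$ of $C_{\lambda'}$ with $\A^3$. Multiply this scheme by $\A^m$, and localize at the generic point of the special fiber. We obtain a discrete valuation ring $O'$ with fraction field $K$ and uniformizer $s$. Its residue field $\kappa'$ is purely transcendental over $\kappa(C_{\lambda'})$.

A $K$-point of $U_\lambda$ gives a vector $(x_0,\dots,x_3)$ over $K(\sqrt s)$, with $x_0=1$, for which $b_iN(x_i)+e_iN(x_0)$ is independent of $i$. This condition is homogeneous. The ring $O'[\sqrt s]$ is a discrete valuation ring with uniformizer $\sqrt s$ and residue field $\kappa'$, and in it the norm of an element reduces to the square of its residue. Multiply the vector by a power of $\sqrt s$ to make it integral and primitive, and then reduce it. The result is a $\kappa'$-point of $C_\lambda$. Specializing the transcendental parameters, we get a $\kappa(C_{\lambda'})$-point of $C_\lambda$, and hence the required morphism.

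Next we describe $C_\lambda$ as a twist. Let $A_\lambda$ be the complex curve obtained from \eqref{eq:C} by replacing every $b_i$ by $1$. Let $\varepsilon_i$ change the sign of $u_i$, for $i=0,\dots,3$. These involutions generate a group $G\cong(\Z/2)^3$, with $\varepsilon_0=\varepsilon_1\varepsilon_2\varepsilon_3$. At most one coordinate vanishes at any point of $A_\lambda$. Hence the fixed points of $\varepsilon_i$ are the points with $u_i=0$, and the subgroup $G^+\cong(\Z/2)^2$ of even sign changes acts freely. The functions $z=u_1^2/u_0^2$ and $y=u_1u_2u_3/u_0^3$ identify $A_\lambda/G^+$ with $E_\lambda$. For $i\geq1$, the fixed points of $\varepsilon_i$ are the points above $P_i$. Choose an origin on $A_\lambda$ with $u_0=0$. Then $\varepsilon_0=-1$, and $G^+$ acts by translations, through an isomorphism $\theta\colon G^+\to A_\lambda[2]$. Let $\theta'$ be the corresponding isomorphism for $\lambda'$.

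Choose square roots of the $a_i$ in $\bar\kappa$. Dividing $u_i$ by $\sqrt{a_i}$, for $i=1,2,3$, identifies $C_\lambda$ with $A_\lambda$ over $\bar\kappa$, and likewise for $\lambda'$. An element $\sigma\in\op{Gal}(\bar\kappa/\kappa)$ acts on the three square roots by a sign change $\chi(\sigma)$, which lies in $G^+$ because $a_3=a_1a_2$. Our morphism thus becomes a $\bar\kappa$-morphism $\psi\colon A_{\lambda'}\to A_\lambda$ with
\[
{}^\sigma\psi=\chi(\sigma)\circ\psi\circ\chi(\sigma)^{-1}.
\]
Write $\psi=\phi+c$, where $\phi$ is a homomorphism and $c\in A_\lambda(\bar\kappa)$. Homomorphisms between complex elliptic curves are defined over $\C$, so
\begin{equation}\label{eq:cocycle}
\sigma(c)-c=\theta(\chi(\sigma))-\phi(\theta'(\chi(\sigma))).
\end{equation}
The right hand side is $2$-torsion. Hence $2c$ is a $\kappa$-point, that is, a morphism $D\to A_\lambda$. Multiplication by two is \'etale, so $c$ is defined over an unramified cover of $D$. Therefore \eqref{eq:cocycle} vanishes whenever $\sigma$ lies in an inertia group.

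Under $\chi$, the inertia groups at simple zeros of $t$ and of $t-1$ map onto $\langle\varepsilon_1\varepsilon_3\rangle$ and $\langle\varepsilon_2\varepsilon_3\rangle$, respectively. These generate $G^+$, and so $\phi\circ\theta'=\theta$. Thus $\phi$ is an isogeny commuting with $G^+$. It also commutes with $\varepsilon_0=-1$, hence with all of $G$. It therefore descends to an isogeny $E_{\lambda'}\to E_\lambda$. Since $\phi$ sends fixed points of $\varepsilon_i$ to fixed points of $\varepsilon_i$, this isogeny sends $P_i$ to $P_i$.
\end{proof}

\section{Isogeny relation}
To pass from varieties over $F$ to varieties over $\C$, we use a standard fact.

\begin{lemma}\label{L:MRC}
Let $F$ be the function field of a complex variety that is not uniruled, and let $Y$ and $Y'$ be geometrically rational varieties over $F$. Then every $\C$-isomorphism $F(Y)\to F(Y')$ maps $F$ onto $F$.
\end{lemma}
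\begin{proof}
A fibration with rationally connected general fiber over a non-uniruled base is the maximal rationally connected fibration of its total space. The latter is birationally unique \cite[IV.5]{Kol}.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{T:family}}
Choose non-isomorphic smooth projective curves $D_1$ and $D_2$ over $\Qbar$, of genus at least three and without non-trivial automorphisms. Choose $s\in\Qbar(D_1)$ with a simple zero $p$, and $t\in\Qbar(D_2)$ such that $t$ and $t-1$ each have a simple zero. Let $F:=\C(D_1\times D_2)$. Then $(F,s,t)$ is ramified, with $D=\{p\}\times D_2$. Let $X_\lambda$ be the sixfold defined by \eqref{eq:U} over the open subset of $D_1\times D_2$ where $s,t$ are regular and $st(t-1)\neq0$. Its function field is $F(U_\lambda)$.

Proposition~\ref{P:isog} shows that \eqref{i:isog} implies \eqref{i:bir}, which trivially implies \eqref{i:stable}. Assume \eqref{i:stable}, so that for some $m$ there is a $\C$-isomorphism
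\[
F(U_\lambda)(w_1,\dots,w_m)\cong F(U_{\lambda'})(w_1,\dots,w_m).
\]
By Lemma~\ref{L:MRC}, it restricts to a birational automorphism of $D_1\times D_2$. This surface has ample canonical class, so its birational automorphisms are regular. Its automorphism group is $\op{Aut}(D_1)\times\op{Aut}(D_2)$, which is trivial. Hence the isomorphism is the identity on $F$, and it gives a point of $U_\lambda$ over the field on the right. Now Proposition~\ref{P:recover} yields \eqref{i:isog}.\qed

\subsection*{Hecke orbits}
Let $\HH$ be the upper half plane and let $\ell\colon\HH\to\LL$ be the modular lambda function. It is a covering map. The curve $E_{\ell(\tau)}$ is isomorphic to $\C/(\Z\tau+\Z)$, with $P_1,P_2,P_3$ corresponding to $\tau/2$, $1/2$ and $(\tau+1)/2$. Let $\Lambda\subseteq\op{PSL}_2(\R)$ be the image of the group of matrices in $\op{SL}_2(\Z[1/15])$ that are congruent to the identity modulo $2$.

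If $g$ is such a matrix, with bottom row $(c,d)$, and if $15^kg$ is integral, then multiplication by $15^k(c\tau+d)$ is an isogeny
\[
\C/(\Z g\tau+\Z)\to\C/(\Z\tau+\Z)
\]
that respects the labels of the half periods. Hence
\begin{equation}\label{eq:Hecke}
\ell(g\tau)\approx\ell(\tau)\qquad\text{for all }g\in\Lambda\text{ and }\tau\in\HH .
\end{equation}

\begin{proposition}\label{P:dense}
Every class of $\approx$ is dense in $\LL$, and every $\approx$-invariant Lebesgue measurable function $\LL\to\R$ is almost everywhere constant.
\end{proposition}
\begin{proof}
The group $\Lambda$ contains the elementary matrices with off-diagonal entry in $2\Z[1/15]$, so it is dense in $\op{PSL}_2(\R)$. By \eqref{eq:Hecke}, this gives the first assertion. The action of $\op{PSL}_2(\R)$ on $L^\infty(\HH)$ is weak-$*$ continuous. So a bounded $\Lambda$-invariant function is invariant under the whole group, and hence is almost everywhere constant. This gives the second assertion.
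\end{proof}

Together with Theorem~\ref{T:family}, this already shows that birational equivalence is not smooth. The reason for using two primes is the following stronger statement.

\begin{proposition}\label{P:tree}
Let $\LL'\subseteq\LL$ be the complement of a countable $\approx$-invariant set. No countable Borel equivalence relation on $\LL'$ that contains $\approx$ is treeable.
\end{proposition}
\begin{proof}
Let $\HH'$ be the set of points of $\ell^{-1}(\LL')$ with trivial stabilizer in $\Lambda$. It is $\Lambda$-invariant, with countable complement. Suppose that a relation as in the statement is treeable. Its pull-back to $\HH'$ is then countable and treeable, and by \eqref{eq:Hecke} it contains the orbit relation of $\Lambda$. So the orbit relation of $\Lambda$ on $\HH'$ is treeable.

Put $J:=\op{PSL}_2(\Q_3)\times\op{PSL}_2(\Q_5)$, where $\op{PSL}_2$ means $\op{SL}_2/\{\pm1\}$. The group $\Lambda$ is a lattice in $\op{PSL}_2(\R)\times J$ \cite{Bor}. Take a Schottky group in the first factor of $J$, and the group generated by $\op{diag}(5,1/5)$ in the second. Their product is a discrete subgroup $\Delta\cong F_2\times\Z$ of $J$.

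Let $\Lambda$ act diagonally on the left on $\HH'\times J$, and let $\Delta$ act on the right on the second factor. These actions commute, and each has a Borel fundamental domain. Therefore the orbit relations
\[
\text{of }\Lambda\text{ on }\HH'\times J/\Delta\qquad\text{and}\qquad\text{of }\Delta\text{ on }\Lambda\backslash(\HH'\times J)
\]
are both bireducible with that of $\Lambda\times\Delta$ on $\HH'\times J$. The first is treeable, because the projection to $\HH'$ is bijective on orbits, so that a treeing lifts. The second action preserves a finite measure, since $\Lambda$ is a lattice, and it is free, since $\Lambda$ acts freely on $\HH'$. This contradicts Theorem~\ref{T:Gab}.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{T:bir}, except for the unirational case}
Let $n\geq10$. Choose a smooth projective model of the generic member of the family $X_\lambda\times\PP^{n-6}$, and spread it out over $\Qbar$. This gives a Borel map $\C\setminus\Qbar\to\Var$ sending $\lambda$ to a smooth projective model of $X_\lambda\times\PP^{n-6}$. By Theorem~\ref{T:family}, it reduces $\approx$ both to birational and to stable birational equivalence. By Proposition~\ref{P:tree}, neither of these is treeable.\qed

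The unirational case is Theorem~\ref{T:unirat} below.

\section{Entropy and Lipschitz maps}
In this section, $\Gamma$ is a countable non-amenable group. It acts on $2^\Gamma:=\{0,1\}^\Gamma$ by $(\gamma x)(\delta):=x(\gamma^{-1}\delta)$. This action preserves the uniform product measure $\mu$, and it is ergodic and essentially free. We write $H(f)$ for the Shannon entropy of a measurable function $f$ on $2^\Gamma$ with finitely many values.

The following inequality, and its proof by random orderings, are due to Cs\'oka, Harangi and Vir\'ag \cite{CHV}. We repeat the argument in the form needed here.

\begin{lemma}\label{L:ent}
There are a finite set $\Sigma\subseteq\Gamma$ and a constant $c>0$ such that every measurable $f$ with finitely many values satisfies
\[
\sum_{\gamma\in\Sigma}H(f\circ\gamma\mid f)\geq cH(f).
\]
\end{lemma}
\begin{proof}
Since Reiter's condition fails for $\Gamma$, there are $\Sigma$ and $c$ such that
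\[
\sum_{\gamma\in\Sigma}\sum_{\delta\in\Gamma}|w(\delta)-w(\gamma\delta)|\geq2c\sum_{\delta\in\Gamma}w(\delta)
\]
for every finitely supported $w\colon\Gamma\to[0,\infty)$. By approximation, we may assume that $f$ depends only on the coordinates in a finite set $\Phi$.

Order $\Phi$ uniformly at random. For $\delta\in\Phi$, let $w_f(\delta)$ be the expected mutual information of $f$ and $x(\delta)$, conditional on the coordinates preceding $\delta$. Put $w_f(\delta):=0$ outside $\Phi$. As the coordinates are independent, enlarging $\Phi$ does not change $w_f$. The chain rule gives $\sum_\delta w_f(\delta)=H(f)$. Moreover, $w_{f\circ\gamma}(\delta)=w_f(\gamma\delta)$, and $w_{(f,g)}\geq\max(w_f,w_g)$ by monotonicity of conditional mutual information. Hence
\[
H(f,f\circ\gamma)\geq\sum_\delta\max\big(w_f(\delta),w_f(\gamma\delta)\big)=H(f)+\frac12\sum_\delta|w_f(\delta)-w_f(\gamma\delta)| .
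\]
Now sum over $\gamma\in\Sigma$.
\end{proof}

\begin{theorem}\label{T:Lip}
Let $\varphi\colon2^\Gamma\to\R^N$ be a Borel map, and let $g_1,g_2,\dots$ be Lipschitz maps $\R^N\to\R^N$. Suppose that for every $\gamma\in\Gamma$ and almost every $x$, there is a $j$ with $\varphi(\gamma x)=g_j(\varphi(x))$. Then $\varphi$ is constant on a set of positive measure.
\end{theorem}

No integrability condition is imposed on the Lipschitz constants.

\begin{proof}
Suppose that all fibers of $\varphi$ are null. Take $\Sigma$ and $c$ as in Lemma~\ref{L:ent}. Let $q_n(x)$ be the half-open dyadic cube of side $2^{-n}$ containing $\varphi(x)$, and put
\[
I_n(x):=-\log\mu\{y:q_n(y)=q_n(x)\}.
\]
Each $I_n$ is finite almost everywhere, and $I_n\to\infty$ pointwise. Let $m_n$ be a median of $I_n$, so that $m_n\to\infty$.

Given $\epsilon>0$, there is a set $Y$ with $\mu(Y)>1-\epsilon$ on which finitely many of the $g_j$ suffice for all $\gamma\in\Sigma$. The image of a dyadic cube under a Lipschitz map meets a bounded number of dyadic cubes of the same size. So there is a constant $K$, depending on $\epsilon$ but not on $n$, with the following property.
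\begin{itemize}
\item[($*$)] For $\gamma\in\Sigma$, the function $q_n\circ\gamma$ takes at most $K$ values on the intersection of $Y$ with any fiber of $q_n$.
\end{itemize}

We first show that $I_n$ is rarely much larger than $m_n$. Consider a fiber of $q_n$ of measure $p>0$, and let $u>0$. The points $x\in Y$ of this fiber with $I_n(\gamma x)>I_n(x)+u$ lie in at most $K$ fibers of $q_n\circ\gamma$, each of measure less than $e^{-u}p$. Summing over the fibers of $q_n$ gives
\[
\mu\{I_n\circ\gamma>I_n+u\}\leq\epsilon+Ke^{-u}.
\]
Since $\epsilon$ is arbitrary, $\eta_n:=\sum_{\gamma\in\Sigma}\mu\{I_n\circ\gamma>I_n+\sqrt{m_n}\}$ tends to zero. By Fubini's theorem,
\[
\frac1{m_n}\int_{m_n}^{2m_n}\sum_{\gamma\in\Sigma}\mu\{I_n\leq T<I_n\circ\gamma\}\,dT\leq\frac{|\Sigma|}{\sqrt{m_n}}+\eta_n .
\]
Hence we can choose $T_n\in[m_n,2m_n]$ so that the sets $A_n:=\{I_n\leq T_n\}$ satisfy $\mu(A_n\triangle\gamma^{-1}A_n)\to0$ for all $\gamma\in\Sigma$. By Lemma~\ref{L:ent}, the entropy of the indicator function of $A_n$ tends to zero. As $\mu(A_n)\geq1/2$, we conclude that $\mu(A_n)\to1$.

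Let $f_n$ be equal to $q_n$ on $A_n$, and to a single extra symbol elsewhere. The set $A_n$ is a union of fibers of $q_n$ of measure at least $e^{-2m_n}$, so $f_n$ takes at most $e^{2m_n}+1$ values. On the one hand,
\[
H(f_n)\geq\int_{A_n}I_n\,d\mu\geq m_n\,\mu(A_n\cap\{I_n\geq m_n\})\geq\big(\tfrac12-o(1)\big)m_n .
\]
On the other hand, fix $\epsilon$, $Y$ and $K$, and condition on whether or not $x\in Y\cap A_n$. Since $f_n\circ\gamma$ is a function of $q_n\circ\gamma$, property ($*$) gives, for $\gamma\in\Sigma$,
\[
H(f_n\circ\gamma\mid f_n)\leq\log2+\log K+(\epsilon+o(1))\log(e^{2m_n}+1).
\]
Apply Lemma~\ref{L:ent} to $f_n$, divide by $m_n$, and let $n\to\infty$. We get $c/2\leq2\epsilon|\Sigma|$, which is false for small $\epsilon$.
\end{proof}

\begin{corollary}\label{C:Lip}
Let $\rel$ be a Borel equivalence relation on a Borel subset of $\R^N$, contained in the union of countably many graphs of Lipschitz maps $\R^N\to\R^N$. Then every Borel map $\varphi$ from $2^\Gamma$ to this subset, with $\varphi(\gamma x)\,\rel\,\varphi(x)$ for all $\gamma$ and almost all $x$, sends a conull set into a single class. In particular, the universal treeable relation does not reduce to $\rel$.
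\end{corollary}
\begin{proof}
By Theorem~\ref{T:Lip}, the preimage of some class has positive measure. By ergodicity, it is conull. The free part of $2^{F_2}$ is conull and its orbits are null, which gives the last assertion.
\end{proof}

A Lipschitz map from a subset of $\R^N$ to $\R^N$ extends to a Lipschitz map on all of $\R^N$. So the corollary applies to the orbit relation of any countable group of $C^1$-diffeomorphisms of a second countable manifold, once the manifold is embedded in some $\R^N$.

\section{Variety space}
Let $\rel$ be an algebraic equivalence relation on $V=\bigsqcup_nV_n$. For $x\in V_n$, let $d(x)$ be the transcendence degree of $\Qbar(x)$ over $\Qbar$. We call $(d(x),n)$ the \emph{rank} of $x$, and order ranks lexicographically. Let $V^\circ$ be the set of points that have minimal rank in their class.

\begin{proposition}\label{P:section}
The set $V^\circ$ is Borel and meets every class. If $x,y\in V^\circ$ are equivalent, then they lie in the same $V_n$, and the coordinates of $y$ are algebraic over $\Q(x)$.
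\end{proposition}
\begin{proof}
The set of $x\in V_n$ with $d(x)\leq d$ is a countable union of constructible sets. By Chevalley's theorem, so is its saturation under $\rel$. Hence $V^\circ$ is Borel. It clearly meets every class, and does so within a single $V_n$.

Let $k$ be the algebraic closure of $\Q(x)$, and suppose that some coordinate $y_j$ is not in $k$. Let $Z$ and $W$ be the smallest closed sets containing $y$ that are defined over $k$ and over $\Qbar$, respectively. Both are irreducible, $Z\subseteq W$, and $\dim W=d(y)$. The class of $x$ is a union of constructible sets defined over $k$, and one of them contains $y$. So the class contains a dense open subset of $Z$. The $j$-th coordinate is not constant on this subset, and therefore takes a rational value at one of its points $y'$. Then $y'$ lies in a proper closed subset of $W$ defined over $\Qbar$. This gives $d(y')<d(y)$, contradicting $y\in V^\circ$.
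\end{proof}

In particular, $V^\circ$ meets each class in a countable set. By the Lusin--Novikov theorem \cite[18.10]{Kec}, there is a Borel map $r\colon V\to V^\circ$ with $r(x)\,\rel\,x$ for all $x$. The same argument applies to any subcollection of the $V_n$ that meets all classes. So, up to bireducibility, it does not matter which list of families is used to code varieties.

\begin{lemma}\label{L:graphs}
The set of pairs $(x,y)\in\C^N\times\C^N$ with $y$ algebraic over $\Q(x)$ is contained in the union of countably many graphs of Lipschitz maps $\C^N\to\C^N$.
\end{lemma}
\begin{proof}
It suffices to treat one coordinate $y_j$ at a time. This coordinate is a simple root of $P(x,Y)$ for some polynomial $P(X,Y)$ with rational coefficients. By the implicit function theorem, the locus where $P=0$ and $\partial P/\partial Y\neq0$ is covered by countably many graphs of holomorphic functions, each defined and Lipschitz on a ball. Extend these functions to Lipschitz functions on $\C^N$, and let $P$ vary.
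\end{proof}

\begin{theorem}\label{T:alg}
Every algebraic equivalence relation $\rel$ is essentially countable. If $\Gamma$ is a countable non-amenable group and $h\colon2^\Gamma\to V$ is a Borel map with $h(\gamma x)\,\rel\,h(x)$ for all $\gamma$ and almost all $x$, then $h$ sends a conull set into a single class. In particular, the universal treeable relation does not reduce to $\rel$.
\end{theorem}
\begin{proof}
The map $r$ reduces $\rel$ to its restriction to $V^\circ$, which is countable. Put $\varphi:=r\circ h$. By Proposition~\ref{P:section}, the index $n$ with $\varphi(x)\in V_n$ is almost invariant under $\Gamma$, and so it is almost everywhere constant. After changing $\varphi$ on a null set, we may assume that it takes values in $V^\circ\cap V_n$. By Proposition~\ref{P:section} and Lemma~\ref{L:graphs}, Corollary~\ref{C:Lip} applies to the restriction of $\rel$ to this set.
\end{proof}

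We still need a lower bound for isomorphism. It is much easier than the birational one, and reflects the familiar failure of moduli of unpolarized varieties to be separated.

\begin{proposition}\label{P:iso}
For each $n\geq2$, isomorphism of smooth projective complex varieties of dimension $n$ is not treeable.
\end{proposition}
\begin{proof}
Let $A:=(\C/\Z[i])^n$, an abelian variety defined over $\Qbar$. For $p\neq0$, let $A_p$ be its blow-up at $0$ and $p$. The blow-down is the Albanese map. So $A_p\cong A_q$ if and only if an automorphism of the variety $A$ carries $\{0,p\}$ to $\{0,q\}$. This happens if and only if $q\in\op{GL}_n(\Z[i])\,p$. Thus $p\mapsto A_p$ reduces the orbit relation of $\op{GL}_n(\Z[i])$ on $A\setminus\{0\}$ to isomorphism. The subgroup $\op{SL}_2(\Z[i])$ preserves the Haar measure. It acts essentially freely, since the fixed points of a non-trivial element form a proper closed subgroup. Now apply Theorem~\ref{T:Gab}.
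\end{proof}

\subsubsection*{Proof of Theorem~\ref{T:upper}}
By Lemma~\ref{L:alg} and Theorem~\ref{T:alg}, the three relations are Borel and essentially countable, and the universal treeable relation reduces to none of them. In particular, none is universal. By Proposition~\ref{P:iso} and the proof of Theorem~\ref{T:bir} above, none of them reduces to the universal treeable relation.\qed

\section{Variants}

\subsection*{Unirational varieties}
So far, we have relied on a base of general type. A degeneration allows us to replace it by a rational one. We use the stable birational volume of Nicaise and Shinder \cite{NS}, in the following special case of the form given in \cite[\S2]{NO}.

Let $\mathbb K$ be the field of complex Puiseux series in a variable $\epsilon$. There is a homomorphism $\op{Vol}$ from the free abelian group on the stable birational classes over $\mathbb K$ to the one over $\C$, with the following property. Let $g_0,g_1,g_2$ be sections of line bundles on a smooth projective complex variety, defining smooth divisors with normal crossings, such that $g_1g_2+\epsilon g_0=0$ defines a smooth variety $Z$ over $\mathbb K$. Suppose that $M_1:=\{g_1=0\}$, $M_2:=\{g_2=0\}$ and $M_{12}:=M_1\cap M_2$ are irreducible. Then
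\begin{equation}\label{eq:vol}
\op{Vol}[Z]=[M_1]+[M_2]-[M_{12}].
\end{equation}

Let $T:=\PP^1\times\PP^1$, with coordinates $s$ and $t$. Let $g$ be a form of tridegree $(3,1,5)$ on $T\times\PP^2$ with algebraically independent coefficients. As $g$ is linear in $t$, the function field $F$ of the hypersurface $g=0$ is that of $\PP^1\times\PP^2$, with $s$ as the first coordinate. Let $Z_\lambda$ be a smooth projective sevenfold with function field $F(U_\lambda)$. It is unirational, since $F(\sqrt s)$ is purely transcendental over $\C$ and $U_\lambda$ is rational over $F(\sqrt s)$.

\begin{lemma}\label{L:vary}
If $\lambda$, $\lambda'$ and the coefficients of $g$ are algebraically independent over $\Q$, then $Z_\lambda$ and $Z_{\lambda'}$ are not stably birational.
\end{lemma}
\begin{proof}
Stable birational equivalence is insensitive to isomorphisms and extensions of algebraically closed ground fields. So it suffices to treat a single algebraically independent choice over $\mathbb K$. Take $\lambda,\lambda'\in\C$ and $g:=g_1g_2+\epsilon g_0$. Here $g_0,g_1,g_2$ are complex forms of tridegrees $(3,1,5)$, $(0,1,1)$ and $(3,0,4)$, whose coefficients, together with $\lambda$ and $\lambda'$, are algebraically independent.

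Choose a smooth projective variety $W_\lambda$, defined over the algebraic closure of $\Q(\lambda)$, with a morphism to $T$ whose generic fiber is birational to $U_\lambda$ over $\C(s,t)$. This morphism has connected fibers. Pull the $g_i$ back to $W_\lambda\times\PP^2$. By Bertini's theorem, they define smooth divisors with normal crossings, and $g=0$ is a smooth model of $Z_\lambda$. The smooth loci $M_1$, $M_2$ and $M_{12}$ map with connected fibers onto the corresponding loci in $T\times\PP^2$, which are irreducible and dominate $T$. So each of them is irreducible, and birational to the total space of $U_\lambda$ over the corresponding locus. In particular, \eqref{eq:vol} applies.

Let $S\subseteq\PP^1\times\PP^2$ be the surface $g_2=0$. Its canonical bundle $\mathcal O_S(1,1)$ is ample. The three loci can be described as follows.
\begin{itemize}
\item $M_1$ is unirational, for the same reason as $Z_\lambda$.
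\item $M_2$ is birational to the total space of $U_\lambda$ over $S\times\PP^1$, where $t$ is the second coordinate. Its generic fiber over $S$ is geometrically rational. This fiber has a dense set of $\C(S)$-points. Indeed, for each value $t\in\C\setminus\{0,1\}$, the equations \eqref{eq:U} have complex solutions with $v_i=0$ and $z\notin\{0,1,\lambda\}$, and so Proposition~\ref{P:rat} applies.
\item $M_{12}$ is birational to the total space of $U_\lambda$ over $S$, where $t$ is a quotient of two general linear forms on $\PP^2$. The triple $(\C(S),s,t)$ is ramified, with $D$ the smooth plane quartic $s=0$. By Proposition~\ref{P:recover}, the fourfold $U_\lambda$ has no $\C(S)$-point.
\end{itemize}

Suppose that $Z_\lambda$ and $Z_{\lambda'}$ are stably birational. By \eqref{eq:vol}, the variety $M_{12}$ is then stably birational to $M_1$, to $M_2$, or to the analogous variety $M'_{12}$ for $\lambda'$. The first case is impossible because $M_{12}$ dominates $S$. The second is impossible by Lemma~\ref{L:MRC} and the above statements about $\C(S)$-points.

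In the third case, Lemma~\ref{L:MRC} shows that $U_{\lambda'}$ is stably birational over $\C(S)$ to $\sigma^*U_\lambda$, for some birational automorphism $\sigma$ of $S$. Let $k$ be the algebraic closure of the field generated by $\lambda$ and the coefficients of $g_1$ and $g_2$. As $S$ has only finitely many birational automorphisms, $\sigma$ is defined over $k$. Applying automorphisms of $\C$ over $k$, we see that $U_{\lambda''}$ is stably birational over $\C(S)$ to $\sigma^*U_\lambda$ for every $\lambda''\in\C\setminus k$. By Proposition~\ref{P:recover}, all these $\lambda''$ lie in one class of $\approx$. This is absurd, since the classes are countable.
\end{proof}

\begin{theorem}\label{T:unirat}
For each $n\geq11$, birational equivalence of smooth projective unirational complex varieties of dimension $n$ is not treeable.
\end{theorem}
\begin{proof}
Let $k_0$ be the algebraic closure of the field generated by the coefficients of $g$. Spreading out a smooth projective model, we can realize $\lambda\mapsto Z_\lambda\times\PP^{n-7}$ as a Borel map $\C\setminus k_0\to\Var$. Pull birational equivalence back along this map. The resulting Borel relation contains $\approx$, by Proposition~\ref{P:isog}. Its classes are countable, because by Lemma~\ref{L:vary} the class of $\lambda$ lies in the algebraic closure of $k_0(\lambda)$. Now apply Proposition~\ref{P:tree}.
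\end{proof}

This completes the proof of Theorem~\ref{T:bir}.

\subsection*{Fields of moduli}
A smooth projective variety of general type is birational to a variety defined over the algebraic closure of its field of moduli. Theorem~\ref{T:family} shows that this fails for birational types in general.

\begin{corollary}
Let $\lambda$ be transcendental. The subgroup of $\op{Aut}(\C/\Qbar)$ preserving the birational class of $X_\lambda\times\PP^4$ has fixed field $\Qbar$. Yet this class contains no variety defined over $\Qbar$.
\end{corollary}
\begin{proof}
The subgroup consists of those $\sigma$ with $\sigma(\lambda)\approx\lambda$. It contains $\op{Aut}(\C/\Qbar(\lambda))$, so its fixed field lies in $\Qbar(\lambda)$. A rational function of $\lambda$ in the fixed field is constant on the infinite class of $\lambda$, and hence is constant. If the birational class contained a variety defined over $\Qbar$, then the subgroup would be all of $\op{Aut}(\C/\Qbar)$, and the class of $\lambda$ would be uncountable.
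\end{proof}

\subsection*{Future work}
The results above do not determine the exact Borel degree of either classification problem, and I do not know whether the two degrees coincide. The non-smoothness found here for birational equivalence comes from Hecke correspondences, whereas that for isomorphism comes from automorphism groups. This suggests that they may differ. Nor do I know the least dimension in which birational equivalence fails to be smooth, or whether it is smooth on varieties that are not uniruled.

\end{document}
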